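\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem*{thm}{Theorem}

\newcommand{\h}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\defn}[1]{\medskip\noindent\textbf{Definition} (\textit{#1}).}

\begin{document}

\title[Thick triangulations with few simplices]{Thick triangulations of hyperbolic $n$-manifolds with few simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any complete hyperbolic $n$-manifold $M$ we construct a geodesic triangulation of bounded degree whose simplices are uniformly bilipschitz to the standard simplex wherever they meet the thick part. If $M$ is closed, the total number of simplices is $O(\vol M)$ for even $n$, which is optimal, and $O((\vol M)^{(n-1)/(n-3)})$ for odd $n\ge5$. No assumption is made on the systole.
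\end{abstract}

\maketitle

Breslin \cite{Br} proved that a complete hyperbolic $n$-manifold can be triangulated by geodesic simplices so that those lying in the thick part are uniformly bilipschitz to the standard Euclidean simplex. His theorem gives no control in the thin part, and so does not bound the size of the triangulation. Using small round simplices there is expensive: a Margulis tube can need arbitrarily many of them per unit volume. We show that the tubes can be filled much more cheaply with long, narrow geodesic simplices, without losing thickness in the thick part and with bounded degree everywhere.

\begin{thm}
Fix $n\ge2$ and a Margulis constant $\mu$ for $\h^n$. Put $\beta=1$ if $n$ is even, and $\beta=\frac{n-1}{n-3}$ if $n\ge5$ is odd. There is a constant $L=L(n,\mu)$ for which every complete hyperbolic $n$-manifold $M$ has a geodesic triangulation with the following properties.
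\begin{enumerate}
\item Every $n$-simplex meeting the $\mu$-thick part is $L$-bilipschitz diffeomorphic to the standard Euclidean $n$-simplex.
\item Every vertex lies in at most $L$ simplices.
\item If $n\ne3$, every Margulis tube $T$ meets at most $L(1+\vol T)^\beta$ simplices.
\item If $n\ne3$ and $M$ is closed, there are at most $L(\vol M)^\beta$ simplices. If $n\ne3$ and $M$ has finite volume, the same bound holds for a subcomplex obtained from $M$ by removing product neighborhoods of the cusps.
\end{enumerate}
\end{thm}

Part (1) contains Breslin's theorem, and the main new content is in (3) and (4). Any triangulation of a closed hyperbolic $n$-manifold has at least $c(n)\vol M$ simplices \cite[Chapter 6]{Th}. So in even dimensions the least number of simplices in a triangulation is comparable to the volume. No bound in terms of volume exists for $n=3$, because of Dehn filling. We do not know whether the exponent for odd $n\ge5$ can be lowered.

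Gelander conjectured that an irreducible locally symmetric manifold of noncompact type and finite volume, assumed arithmetic if its dimension is $3$, is homotopy equivalent to a simplicial complex of bounded degree and of size linear in the volume \cite[Conjecture 1.3]{Ge}. For arithmetic manifolds this was proved by Gelander in the noncompact case and by Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} in the compact case. Without arithmeticity, Bader, Gelander and Sauer \cite{BGS} obtained such a complex for the thick part. The thin part cannot be ignored, since closed hyperbolic manifolds with arbitrarily short geodesics exist in every dimension \cite{BT}. Parts (2) and (4) prove the conjecture for all even-dimensional real hyperbolic manifolds, and give a triangulation rather than only a homotopy equivalence.

To prove the theorem we cover $M$ by convex polytopes with bounded overlap and then subdivide. The subdivision does not depend on the polytopes being round. In even dimensions a loxodromic isometry preserves a hyperplane, and we cover its tube by prisms which are perpendicular to that hyperplane and run from one side of the tube to the other. Each prism accounts for a definite amount of volume. In odd dimensions there may be no invariant hyperplane, and we use boxes stretched in the directions orthogonal to the orbits of a torus. The thick part is handled by perturbing the vertices of a Delaunay triangulation, an idea taken from \cite{Ed} and \cite{Br}. The boxes are selected by the covering argument for slowly varying norms in \cite[Section 1.4]{Ho}.

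Triangulations by round simplices have been constructed in great generality; see \cite{Sa}, \cite{BDG}, and, for hyperbolic manifolds at the scale of the injectivity radius, \cite{GLLN}. For $n\ge4$, counting such simplices with the help of Reznikov's systole estimate \cite{Re} gives a polynomial bound of degree greater than $2$ (see Remark 1). In dimension $3$, a linear bound for the thick part goes back to J\o rgensen and Thurston (see \cite{KR}), and Alpert and Belolipetsky \cite{AB} found geodesic triangulations of almost linear size for closed arithmetic orbifolds.

\medskip

Throughout, $M=\Gamma\backslash\h^n$ is complete, and not necessarily orientable. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $n$ and $\mu$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Put
\[
\nu=\min\{\mu,1\},\qquad \epsilon=\nu/1000.
\]
A \textit{polytope} is compact and convex, with nonempty interior. A \textit{geodesic triangulation} of $M$ is a locally finite simplicial triangulation whose simplices lift to geodesic simplices in $\h^n$. The \textit{barycenter} of a compact convex polyhedron is the normalized sum of its vertices in the hyperboloid model.

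\defn{displacement} The \textit{displacement function} of $\Gamma$ is $D(p)=\inf_{g\ne1}d(p,gp)$. It equals twice the injectivity radius, and it is $2$-Lipschitz unless $\Gamma$ is trivial, in which case $D=\infty$. The \textit{$\mu$-thick part} of $M$ is the image of $\{D\ge\mu\}$.

\defn{tame family} Let $G$ be a discrete group acting freely on a hyperbolic space. A locally finite $G$-invariant family of polytopes is \textit{tame} if each member has $\lesssim1$ facets, meets $\lesssim1$ members, and is disjoint from its images under $G\setminus\{1\}$. A member $P$ is \textit{clean} if it meets each other member in a proper, possibly empty, face of $P$.

\medskip

The first lemma, a quantitative form of a classical subdivision argument, reduces the theorem to a covering problem.

\begin{lemma}\label{subdivide}
Let $\PP$ be a tame $\Gamma$-invariant family covering $\h^n$. Then $M$ has a geodesic triangulation whose lift has the following properties. Every simplex lies in a member of $\PP$, and every member meets $\lesssim1$ simplices. If a member $P$ and all the members meeting it are clean, then $P$ is triangulated by its barycentric subdivision.
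\end{lemma}

\begin{proof}
Enumerate the $\Gamma$-orbits in $\PP$. Cut each member $P$ along the facet hyperplanes of all members whose interiors meet that of $P$. This yields $\lesssim1$ pieces, each a polytope with $\lesssim1$ facets. Given a piece and a member, either the member contains the piece or it misses the interior of the piece. Discard the pieces of $P$ that lie in a member of an earlier orbit, and call the remaining pieces \textit{tiles}. The tiles form a locally finite invariant family with disjoint interiors. A point lying on none of the facet hyperplanes belongs to a tile of the earliest member containing it. Such points are dense, so the tiles cover $\h^n$.

The tiles need not meet face to face. For a tile $Q$ and $x\in Q$, let $F_Q(x)$ be the face of $Q$ having $x$ in its relative interior. Define the \textit{cell} of $x$ to be
\[
e(x)=\bigcap_{Q\ni x}\operatorname{relint}F_Q(x).
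\]
Let $y\in e(x)$. In the Klein model, every tile containing $x$ has the same tangent cone at $y$ as at $x$. These tiles cover a neighborhood of $x$, so they cover a neighborhood of $y$, and therefore no other tile contains $y$. Thus $e(y)=e(x)$, and the cells partition $\h^n$.

The cell $e(x)$ is the relative interior of the convex polyhedron $\bigcap_{Q\ni x}F_Q(x)$. Every face of a tile is a union of cells, so the relative boundary of $e(x)$ is a union of cells, necessarily of lower dimension. By induction on dimension, triangulate each closed cell by coning its boundary to its barycenter. The result is an invariant geodesic triangulation of $\h^n$ whose simplices correspond to chains of cells. Closed cells embed in $M$, so a chain is determined up to $\Gamma$ by its image. Hence the quotient is a simplicial complex.

A cell in a tile $Q$ is determined by a list of faces of the $\lesssim1$ tiles meeting $Q$. So $Q$ contains $\lesssim1$ simplices, and each member meets $\lesssim1$ simplices. Finally, a clean member is itself a tile. If $P$ and its neighbors are clean, then $F_Q(x)=F_P(x)$ whenever $x\in P\cap Q$, so the cells in $P$ are its open faces.
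\end{proof}

Next we cover the thick part. This is essentially Breslin's result, and we give a short proof of the form we need.

\begin{lemma}\label{thick}
There is a tame $\Gamma$-invariant family $\PP_0$ of geodesic $n$-simplices which meet face to face, cover $\{D\ge\nu/2\}$, lie in $\{D\ge\nu/4\}$, and have diameter at most $4\epsilon$. Up to isometry they belong to a compact set of nondegenerate simplices depending only on $n$ and $\mu$.
\end{lemma}

\begin{proof}
Take a maximal invariant $\epsilon$-separated subset of $\{D\ge\nu/4\}$. We move its orbits one at a time, equivariantly, by less than $\epsilon/4$. When the orbit of $p$ is reached, let $Y$ be the set of points already moved that lie within $10\epsilon$ of $p$. This set is $\epsilon/2$-separated, so $|Y|\lesssim1$. Choose the new position of $p$ at distance at least $\eta$ from every totally geodesic subspace spanned by at most $n$ points of $Y$, and off every sphere circumscribing a nondegenerate $n$-simplex with vertices in $Y$. The excluded part of $B(p,\epsilon/4)$ has volume $\lesssim\eta$, so this is possible for some $\eta=\eta(n,\mu)>0$.

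Let $S$ be the resulting set. The points of a subset of $S$ of diameter at most $4\epsilon$ lie in different orbits, and can be listed in the order in which they were moved. If there are $n+1$ of them, each is at distance at least $\eta$ from the span of its predecessors. They therefore span a simplex in a fixed compact set of nondegenerate simplices. If there are $n+2$ of them, they do not lie on a sphere.

Add to $S$ a maximal $2\epsilon$-separated set of points at distance at least $2\epsilon$ from $S$. The new points lie in $\{D<\nu/4\}$, and the enlarged set $S'$ is locally finite and $2\epsilon$-dense in $\h^n$. Its Delaunay tessellation (see \cite{De}) is a locally finite face-to-face tiling of $\h^n$. The tiles are the $n$-dimensional convex hulls of sets $S'\cap\partial B$, where $B$ is a ball whose interior misses $S'$. Such a ball has radius at most $2\epsilon$.

Let $\PP_0$ consist of the tiles meeting $\{D\ge\nu/2\}$. A ball of radius at most $2\epsilon$ meeting this set lies in $\{D>\nu/4\}$. So $\PP_0$ is determined by $S$, is invariant, and consists of simplices from the compact set above. They embed in $M$ and have volume $\gtrsim1$, so tameness follows by packing.
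\end{proof}

We also need a standard covering of Whitney type.

\begin{lemma}\label{whitney}
Let $G$ be a discrete group acting freely on $\h^k$, $1\le k\le n$, with displacement function $\delta$. Every invariant set $X\subset\{\delta\le1\}$ is covered by a tame $G$-invariant family of polytopes $\Delta_j$, with equivariantly chosen centers $p_j\in X$, such that
\[
B(p_j,c\delta_j)\subset\Delta_j\subset B(p_j,\delta_j/100)
\]
and the balls $B(p_j,c\delta_j)$ are pairwise disjoint. Here $\delta_j=\delta(p_j)$ and $c=c(n)>0$.
\end{lemma}

\begin{proof}
For small $c$, choose a maximal invariant set $\{p_j\}\subset X$ for which the balls $B(p_j,c\delta_j)$ are disjoint. Each $p\in X$ satisfies $d(p,p_j)\le c(\delta(p)+\delta_j)$ for some $j$, and then $d(p,p_j)\le3c\delta_j$ because $\delta$ is $2$-Lipschitz. Choose $\Delta_j$ equivariantly to be a cube circumscribed about $B(p_j,3c\delta_j)$ in the Klein model centered at $p_j$. If $c$ is small, $\Delta_j$ lies in $B(p_j,\delta_j/100)$, and so is disjoint from its translates. If $\Delta_i$ meets $\Delta_j$ then $\delta_i\asymp\delta_j$. Bounded overlap and local finiteness follow by packing the disjoint balls.
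\end{proof}

\defn{Margulis tube} A \textit{Margulis tube} $T$ is a component of the complement of the $\mu$-thick part which contains a closed geodesic. By the Margulis lemma \cite[Chapter D]{BP}, a component $\widetilde T$ of its preimage has infinite cyclic stabilizer $\langle\gamma\rangle$, with $\gamma$ loxodromic of translation length $\ell<\mu$. If $D_\gamma$ is the displacement function of $\langle\gamma\rangle$, then $\widetilde T=\{D_\gamma<\mu\}$ and $D=D_\gamma$ on $\widetilde T$.

\medskip

Given a tube, we use coordinates $(t,x)\in\R\times\R^{n-1}$, $|x|<1$, for the point $(\cosh t,\sinh t,x)/h(x)$ of the hyperboloid, where $h(x)=\sqrt{1-|x|^2}$. We arrange that $\gamma(t,x)=(t+\ell,Ax)$ with $A\in O(n-1)$. The distance $d$ between $(t,x)$ and $(t',x')$ satisfies
\begin{equation}\label{dist}
4\sinh^2\frac d2=\frac{4\sinh^2\frac{t-t'}2+|x-x'|^2+(h(x)-h(x'))^2}{h(x)h(x')}.
\end{equation}
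For every $x\in\R^{n-1}$ put
\[
\sigma_k(x)=\Big(4\sinh^2\frac{k\ell}2+|A^kx-x|^2\Big)^{1/2},\qquad \sigma(x)=\min_{k\ge1}\sigma_k(x).
\]
Then $\sigma\ge\ell$, and
\begin{equation}\label{sigma}
2\sinh\frac{D_\gamma}2=\frac{\sigma}{h},\qquad u\,\sigma(x)\le\sigma(ux)\le\sigma(x)\quad(0\le u\le1).
\end{equation}

Let $m=\lfloor(n-1)/2\rfloor$ and $N=\lceil\ell^{-1/(m+1)}\rceil$. The rotation $A^2$ has at most $m$ angles, so by the pigeonhole principle $\|A^{2k}-I\|\le2\pi/N$ for some $1\le k\le N^m$. This gives the familiar estimate (compare \cite{Re})
\begin{equation}\label{dirichlet}
\sigma(x)\lesssim\ell^{1/(m+1)}\qquad(|x|\le1).
\end{equation}

\defn{short tube} By \eqref{dirichlet} we can fix $\ell_0=\ell_0(n,\mu)>0$ so that $\ell<\ell_0$ implies $\sigma(x)\le\epsilon^2/(100n)$ for $|x|\le1$. The tube $T$ is \textit{short} if $\ell<\ell_0$.

\medskip

The volume of a tube is governed by the quantity
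\[
W=\ell\int_{S^{n-2}}\sigma(\omega)^{1-n}\,d\omega .
\]

\begin{lemma}\label{volume}
If $T$ is short, then $\vol T\asymp W\gtrsim\ell^{1-\frac{n-1}{m+1}}\gtrsim1$. For any tube $T$, the $1$-neighborhood of $T$ in $M$ has volume $\lesssim1+\vol T$.
\end{lemma}

\begin{proof}
Write $x=\omega\tanh r$ with $|\omega|=1$. Then $r$ is the distance to the axis, $h=1/\cosh r$, and the volume element is $\cosh r\sinh^{n-2}r\,dt\,dr\,d\omega$. So the quotient of $\{\sigma(\omega)\sinh r<a\}$ by $\langle\gamma\rangle$ has volume $a^{n-1}W/(n-1)$. By \eqref{sigma},
\begin{equation}\label{polar}
\sigma(\omega)\sinh r\le2\sinh(D_\gamma/2)\le\sigma(\omega)\cosh r.
\end{equation}
The $1$-neighborhood of $\widetilde T$ lies in $\{D_\gamma\le\mu+2\}$, so its image has volume $\lesssim W$. If $T$ is not short, then $\sigma\ge\ell_0$ and $W\lesssim1$. If $T$ is short, then $\widetilde T$ contains $\{\sigma(\omega)\sinh r<\nu/2\}$, so $\vol T\gtrsim W$. The lower bound on $W$ follows from \eqref{dirichlet}.
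\end{proof}

\noindent\textit{Remark 1.} Filling a short tube with round simplices of size comparable to $D$ takes about $\int_TD^{-n}$ of them. By \eqref{polar} and $D\ge\ell$, this integral is $\lesssim W/\ell$. Lemma \ref{volume} then gives a bound in terms of $\vol T$ with exponent $\frac{2(n-1)}{n-2}$ for even $n\ge4$ and $\frac{2(n-1)}{n-3}$ for odd $n\ge5$. No linear bound for the integral is possible: if $A=I$ it is $\asymp\ell^{1-n}$, whereas $\vol T\asymp\ell^{2-n}$.

\defn{good cover} Let $T$ be short. The \textit{outer part} of a polytope $P$ is $P\cap\{D_\gamma\ge\epsilon/2\}$. A \textit{good cover} for $T$ is a tame $\langle\gamma\rangle$-invariant family with finitely many orbits such that
\begin{itemize}
\item[(a)] its union contains $\{D_\gamma<\epsilon\}$ and lies in $\{D_\gamma<\nu/4\}$;
\item[(b)] the outer part of each member is covered by two sets of diameter $\lesssim1$, and each ball of radius $1$ meets the outer parts of $\lesssim1$ members.
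\end{itemize}
Its \textit{size} is the number of orbits.

\medskip

The next lemma is the source of the linear bound. Its hypothesis on $A$ always holds for even $n$, since $A$ then acts on a space of odd dimension.

\begin{lemma}\label{prisms}
If $T$ is short and $A$ has a real eigenvalue, then $T$ has a good cover of size $\lesssim\vol T$.
\end{lemma}

\begin{proof}
A real eigenvector $\xi$ of $A$ gives a $\gamma$-invariant hyperplane $\Pi=\{x\cdot\xi=0\}$. Describe a point of $\h^n$ as $(p,u)$, where $p$ is its orthogonal projection to $\Pi$ and $u$ is its signed distance from $\Pi$. The metric is $du^2+\cosh^2u\;g_\Pi$, the action is $\gamma(p,u)=(\gamma p,\pm u)$, and
\[
\cosh d((p,u),(p',u'))=\cosh u\cosh u'\cosh d(p,p')-\sinh u\sinh u'.
\]
Let $\delta$ be the restriction of $D_\gamma$ to $\Pi$. The distance formula gives
\begin{equation}\label{fermi}
\cosh u\,\sinh\frac{\delta(p)}2\le\sinh\frac{D_\gamma(p,u)}2\le\cosh u\,\sinh\delta(p).
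\end{equation}
For the upper bound, note that if $\gamma^k$ realizes $\delta(p)$, then $\gamma^{2k}$ preserves $u$ and moves $p$ by at most $2\delta(p)$.

Apply Lemma \ref{whitney} to $\langle\gamma\rangle$ acting on $\Pi$, with $X=\{\delta<\epsilon\}$. Define $u_j>1$ by $\delta_j\cosh u_j=10\epsilon$, and let
\[
P_j=\{(p,u):p\in\Delta_j,\ |\tanh u|\le\tanh u_j\cosh d(p,p_j)\}.
\]
This prism is an intersection of half-spaces. Its sides lie in the hyperplanes perpendicular to $\Pi$ along the facets of $\Delta_j$. Its ends lie in the hyperplanes perpendicular to the geodesic $\{p_j\}\times\R$ at $(p_j,\pm u_j)$. It contains $\Delta_j\times[-u_j,u_j]$. Since $1/\cosh u_j\ge100\delta_j$, every point of $P_j$ satisfies
\[
\frac1{\cosh^2u}\ge\frac1{\cosh^2u_j}-\sinh^2d(p,p_j)\ge\frac1{4\cosh^2u_j}.
\]
So $P_j$ is a polytope on which $\cosh u\le2\cosh u_j$. Two prisms meet only if their bases do, so the family $\{P_j\}$ is tame.

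On $\Delta_j$ we have $|\delta-\delta_j|\le\delta_j/50$. By \eqref{fermi},
\begin{equation}\label{onprism}
D_\gamma\le3\delta_j\cosh u\le60\epsilon<\nu/4\quad\text{on }P_j.
\end{equation}
Conversely, if $D_\gamma(p,u)<\epsilon$, then \eqref{fermi} gives $\delta(p)<\epsilon$ and $\delta(p)\cosh u<2\epsilon$. So $p$ lies in some $\Delta_j$, and $|u|<u_j$. This proves (a).

Now consider the sets
\[
Z_j^\pm=\{(p,u):p\in B(p_j,c\delta_j),\ u_j-1\le\pm u\le u_j\}\subset\widetilde T.
\]
They are pairwise disjoint and are permuted by $\gamma$. Because $\delta_j\cosh u_j=10\epsilon$, each has diameter $\lesssim1$ and volume $\gtrsim1$. Hence there are $\lesssim\vol T$ orbits of prisms. On the outer part of $P_j$, \eqref{onprism} gives $\cosh u\asymp\cosh u_j$. So each point of the outer part is at distance $\lesssim1$ from $Z_j^+$ or $Z_j^-$, and (b) follows by packing.
\end{proof}

In the next three lemmas, $T$ is short and $A$ has no real eigenvalue. Then $n=2m+1$, and we may identify $\R^{n-1}$ with $\C^m$ so that $A$ rotates the $i$th factor by an angle $\theta_i$. With $\alpha_{k,i}=2|\sin(k\theta_i/2)|$ we have
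\[
\sigma_k(x)^2=4\sinh^2\frac{k\ell}2+\sum_i\alpha_{k,i}^2|x_i|^2.
\]

\defn{adapted norm} For $p=(t,x)\in\R\times\C^m$ put
\[
b_i(x)=\max\big\{\sigma(x),\ \min\{|x_i|,1-|x|\}\big\}.
\]
Given $v=(v_0,v_1,\dots,v_m)\in\R\times\C^m$, let $v_i^{\parallel}$ and $v_i^\perp$ be the real components of $v_i$ parallel and perpendicular to $x_i$. The \textit{adapted norm} at $p$ is given by
\[
\|v\|_p^2=\frac{v_0^2}{\sigma(x)^2}+\sum_i\Big(\frac{(v_i^\parallel)^2}{b_i(x)^2}+\frac{(v_i^\perp)^2}{\sigma(x)^2}\Big).
\]
If $|x_i|\le\sigma(x)$, the $i$th summand is $|v_i|^2/\sigma(x)^2$, and this defines it when $x_i=0$. Let $E(p,r)=\{q:\|q-p\|_p\le r\}$. Note that $\gamma E(p,r)=E(\gamma p,r)$.

\medskip

We first check that these norms vary slowly and that their small balls embed in the quotient.

\begin{lemma}\label{slow}
Let $p=(t,x)$ with $|x|<1$, and let $q=(t',x')\in E(p,\frac1{10})$. Then $\sigma(x')/\sigma(x)$ and $b_i(x')/b_i(x)$ lie in $[\frac45,\frac65]$, and
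\[
\tfrac12\|\cdot\|_p\le\|\cdot\|_q\le2\|\cdot\|_p.
\]
Moreover, $E(p,\frac1{10})$ is disjoint from its images under nontrivial powers of $\gamma$.
\end{lemma}

\begin{proof}
Write $s=\sigma(x)$ and $b_i=b_i(x)$. Since $s\le b_i$, we have $\sum|x_i'-x_i|^2/b_i^2\le1/100$. Since $b_i\le\max\{s,|x_i|\}$, we have $\alpha_{k,i}b_i\le2\sigma_k(x)$. Therefore
\[
|\sigma_k(x')-\sigma_k(x)|\le|(A^k-I)(x'-x)|\le\sigma_k(x)/5
\]
for all $k$, which proves the claim for $\sigma$. Next, $b_i$ is the smaller of $\max\{s,|x_i|\}$ and $\max\{s,1-|x|\}$. In passing from $x$ to $x'$, each of these changes by at most a fifth of its value, and hence so does $b_i$.

Compare the norms one factor at a time. The comparison is now immediate for $v_0$, and for $v_i$ when $|x_i|\le s$. If $|x_i|>s$, then $b_i\le|x_i|$, so the angle $\psi$ between $x_i$ and $x_i'$ is acute and satisfies $\tan\psi\le s/(9b_i)$. Rotating an ellipse with semiaxes $b_i\ge s$ through such an angle changes its norm by a factor of at most $10/9$. Changing the semiaxes costs a further factor of at most $5/4$, and the product is less than $2$.

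Finally, suppose that $q$ and $\gamma^kq$ both lie in $E(p,\frac1{10})$, with $k\ge1$. Then $v=\gamma^kq-q$ has $\|v\|_q\le2/5$. In particular $k\ell\le1$, so $4\sinh^2(k\ell/2)\le2v_0^2$. If $|x_i'|>\sigma(x')$, then, taking components at $q$,
\[
|x_i'|(1-\cos k\theta_i)=|v_i^\parallel|\le\tfrac25b_i(x')\le\tfrac25|x_i'|.
\]
Thus $\cos k\theta_i>0$, so $|v_i^\parallel|\le|v_i^\perp|$ and $|v_i|^2\le2(v_i^\perp)^2$. For the other indices, $b_i(x')=\sigma(x')$. Adding up, $\sigma_k(x')^2\le2\sigma(x')^2\|v\|_q^2<\sigma(x')^2$, a contradiction.
\end{proof}

We can now replace the ellipsoids by hyperbolic polytopes.

\begin{lemma}\label{boxes}
The tube $T$ has a good cover of size $\lesssim J$, where
\[
J=\ell\int_{|x|<1}\frac{dx}{\sigma^{m+1}\,b_1\cdots b_m}.
\]
\end{lemma}

\begin{proof}
Let $\kappa=1/(100\sqrt n)$. Choose a maximal $\gamma$-invariant set of points $p_j=(t_j,a_j)$ in $\{D_\gamma<\epsilon\}$ for which the ellipsoids $E(p_j,\kappa)$ are pairwise disjoint. By Lemma \ref{slow}, any single orbit has this disjointness property, and if $E(p,\frac1{10})$ meets $E(p_j,\frac1{10})$ then the norms at $p$ and $p_j$ agree up to a factor $4$. Maximality therefore shows that the ellipsoids $E(p_j,5\kappa)$ cover $\{D_\gamma<\epsilon\}$. If $E(p_i,\frac1{10})$ meets $E(p_j,\frac1{10})$, then $E(p_i,\kappa)$ lies in $E(p_j,1)$ and takes up at least $(\kappa/4)^n$ of its Lebesgue measure. For each $j$ this can happen for only $\lesssim1$ indices $i$.

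Write $s=s_j=\sigma(a_j)$, so that $s\le\epsilon^2/(100n)$. The map
\[
\Phi_j(t,x)=(t_j+\tau,y),\qquad\tau=\tanh(t-t_j),\quad y=\frac{x}{\cosh(t-t_j)},
\]
is defined on $\R\times\C^m$ and identifies $\h^n$ with the Klein ball $\tau^2+|y|^2<1$. Choose equivariantly a cube $B_j$, for the Euclidean norm $\|\cdot\|_{p_j}$, circumscribed about $E(p_j,6\kappa)$. Then $B_j\subset E(p_j,\frac6{100})$. The region $\{|t-t_j|\le s,\ |x|\le2\}$ contains both $E(p_j,\frac1{10})$ and $\Phi_j^{-1}(B_j)$. On this region $\Phi_j$ moves points by at most $2s^2$ in the standard norm, and so by at most $2s\le\kappa$ in $\|\cdot\|_{p_j}$. Hence
\begin{equation}\label{sandwich}
E(p_j,5\kappa)\subset\Phi_j^{-1}(B_j)\subset E(p_j,\tfrac1{10}).
\end{equation}

Suppose first that $1-|a_j|\ge s$. On $E(p_j,\frac1{10})$ we then have $h^2\ge1-|x|\ge0.9s$, so $D_\gamma\le\sigma/h\le2\sqrt s<\epsilon/2$. Thus $P_j=\Phi_j^{-1}(B_j)$ is a polytope in $\h^n$ with empty outer part.

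Suppose instead that $1-|a_j|<s$. Then every $b_i(a_j)$ equals $s$, and $E(p_j,r)$ is a round ball of radius $rs$. The cube may leave the Klein ball, so we truncate it. Put $\omega=a_j/|a_j|$ and
\[
P_j=\Phi_j^{-1}\Big(B_j\cap\Big\{y\cdot\omega\le1-\frac{s^2}{16\epsilon^2}\Big\}\Big).
\]
On $B_j$ we have $y\cdot\omega\ge0$, and the component of $(\tau,y)$ orthogonal to $(0,\omega)$ has length at most $s$. So on $P_j$,
\begin{equation}\label{hlower}
1-|x|^2\ge1-\tau^2-|y|^2\ge\frac{s^2}{16\epsilon^2}-s^2\ge\frac{s^2}{25\epsilon^2}.
\end{equation}
Thus $P_j$ is a compact convex polyhedron in $\h^n$ on which $D_\gamma\le\sigma/h\le6\epsilon$. At a point of $E(p_j,5\kappa)$ with $D_\gamma<\epsilon$, we have $h>\sigma/(2\epsilon)\ge0.4s/\epsilon$, and so
\[
y\cdot\omega\le|x|\le1-\frac{h^2}2<1-\frac{s^2}{16\epsilon^2}.
\]
The truncation therefore removes no such point, and $p_j$ is an interior point of $P_j$.

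The polytopes $P_j$ satisfy (a). On $E(p_j,\kappa)$, the integrand of $J$ is comparable to the reciprocal of the Lebesgue measure of $E(p_j,\kappa)$. In both cases a definite fraction of this ellipsoid lies in $\{|x|<1\}$. The ellipsoids are disjoint, so the number of orbits is $\lesssim J<\infty$. Tameness follows from \eqref{sandwich}, Lemma \ref{slow} and the first paragraph.

Only truncated polytopes have nonempty outer parts. On the outer part of $P_j$ we have $\sigma/h\ge\epsilon/2$, which together with \eqref{hlower} gives $h\asymp s_j$. By \eqref{dist} and \eqref{sandwich}, the outer part has diameter $\lesssim1$. Now suppose it meets the ball of radius $1$ about a point $q\in\h^n$. Since $\log h=-\log\cosh r$ is $1$-Lipschitz on $\h^n$, we get $s_j\asymp h(q)$. By \eqref{dist}, the Euclidean distance from $p_j$ to $q$ is then $\lesssim h(q)$. The disjoint round balls $E(p_j,\kappa)$ have radius $\asymp h(q)$, so there are $\lesssim1$ such indices $j$. This proves (b).
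\end{proof}

It remains to estimate the integral.

\begin{lemma}\label{integral}
We have $J\lesssim W\log(1/\ell)+\sqrt{W/\ell}$. If $n\ge5$, then $J\lesssim(\vol T)^{(n-1)/(n-3)}$.
\end{lemma}

\begin{proof}
First let $|x|\ge1/2$ and $\omega=x/|x|$. Then $\sigma(x)\ge\sigma(\omega)/2$. Every $b_i$ is at least $\sigma$, and for an index maximizing $|x_i|$ we have $b_i\gtrsim\max\{\ell,1-|x|\}$. So the integrand is $\lesssim\sigma(\omega)^{-2m}/\max\{\ell,1-|x|\}$. As $2m=n-1$, this region contributes $\lesssim W\log(1/\ell)$.

Where $|x|\le1/2$ we have $b_i\ge|x_i|$. The function $\sigma$ depends only on $\rho=(|x_1|,\dots,|x_m|)$. Using polar coordinates in each factor, the contribution of this region is at most a constant times
\begin{equation}\label{layer}
\ell\int_{[0,1]^m}\frac{d\rho}{\sigma(\rho)^{m+1}}=(m+1)\,\ell\int_\ell^\infty\frac{f(s)}{s^{m+2}}\,ds,
\end{equation}
where $f(s)$ is the measure of $\{\rho\in[0,1]^m:\sigma(\rho)<s\}$.

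Fix $s$. For each $k\ge1$ with $2\sinh(k\ell/2)<s$, form the box $\prod_i[0,w_i]$, where $w_i$ is the least integer power of $2$ that is at least $\min\{1,s/\alpha_{k,i}\}$ (and $w_i=1$ if $\alpha_{k,i}=0$). Let $\mathcal R$ be the set of distinct boxes obtained. It has at most $s/\ell$ elements, it covers the set measured by $f(s)$, and $\sigma\lesssim s$ on each of its boxes.

Distinct boxes $R\in\mathcal R$ have disjoint corners $\prod_i(w_i/2,w_i]$. The points $x\in\C^m$ for which $\rho$ lies in the corner of $R$ form a set of measure $(3\pi/4)^m|R|^2$. Such a point has $|x|\le\sqrt m$, so by \eqref{sigma},
\[
|x|\,\sigma(x/|x|)\le\sqrt m\,\sigma(x)\lesssim s.
\]
In polar coordinates on $\C^m$, the set where $|x|\,\sigma(x/|x|)\lesssim s$ is seen to have measure $\lesssim s^{2m}W/\ell$. Hence $\sum_{R}|R|^2\lesssim s^{2m}W/\ell$, and the Cauchy--Schwarz inequality gives
\[
f(s)\le\sum_{R\in\mathcal R}|R|\lesssim(s/\ell)^{1/2}s^m\sqrt{W/\ell}.
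\]
So \eqref{layer} is $\lesssim\sqrt{W/\ell}$, which proves the first claim.

If $m\ge2$, Lemma \ref{volume} gives $1/\ell\lesssim W^{(m+1)/(m-1)}$ and $W\asymp\vol T$. Both terms are therefore $\lesssim(\vol T)^{m/(m-1)}$, and $\frac m{m-1}=\frac{n-1}{n-3}$.
\end{proof}

\noindent\textit{Proof of Theorem.} We cover $\h^n$ by three families and apply Lemma \ref{subdivide}. Let $\PP_0$ be given by Lemma \ref{thick}. Let $X$ be obtained from $\{D\le\nu/2\}$ by deleting the points that lie over a short tube and have $D<\epsilon$. Let $\PP_1$ be the cover of $X$ given by Lemma \ref{whitney} for $\Gamma$. By Lemmas \ref{prisms}, \ref{boxes} and \ref{integral}, each short tube $T$ has a good cover, whose size is $\lesssim(\vol T)^\beta$ if $n\ne3$. Let $\PP_2$ consist of all $\Gamma$-translates of the members of these covers. The lifts of the tubes are disjoint and form a locally finite family, so $\PP_2$ is tame.

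The family $\PP=\PP_0\cup\PP_1\cup\PP_2$ covers $\h^n$. To see that it is tame, we must bound the intersections between different $\PP_i$. The members of $\PP_0\cup\PP_1$ have diameter less than $1$. Those of $\PP_0$ have disjoint interiors and volume $\gtrsim1$, and those of $\PP_1$ that meet $\{D\ge\epsilon/2\}$ contain disjoint balls of radius $\gtrsim1$. So a subset of $\{D\ge\epsilon/2\}$ of diameter $\lesssim1$ meets $\lesssim1$ members of $\PP_0\cup\PP_1$. This bounds the intersections between $\PP_0$ and $\PP_1$. By (a), members of $\PP_0$ and $\PP_2$ never meet. A member of $\PP_1$ lies in $\{D\le0.51\nu\}$, and hence in a single component of $\{D<\mu\}$. If this component lies over a short tube, then $D\ge\epsilon/2$ on the member, so it meets members of $\PP_2$ only in their outer parts. Condition (b) now bounds these intersections in both directions.

Triangulate $M$ by Lemma \ref{subdivide}. Property (2) is immediate. A member of $\PP$ that meets $\{D\ge\mu\}$ belongs to $\PP_0$. It and its neighbors in $\PP_0$ lie in $\{D\ge\nu-16\epsilon\}$, so they miss the members of $\PP_1\cup\PP_2$ and are clean. Thus an $n$-simplex meeting the thick part belongs to the barycentric subdivision of a member of $\PP_0$. By Lemma \ref{thick}, such simplices range over a compact set of nondegenerate shapes depending only on $n$ and $\mu$. Their parametrizations by normalized convex combinations of the vertices are therefore uniformly bilipschitz. This proves (1).

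From now on let $n\ne3$. If a member of $\PP_1$ lies over a tube, its center has $D\ge\min\{\epsilon,\ell_0\}$. By packing and Lemma \ref{volume}, the number of orbits in $\PP_0\cup\PP_1$ whose images meet a given tube $T$ is $\lesssim1+\vol T$. The number of such orbits in $\PP_2$ is $\lesssim(\vol T)^\beta$. Each member contains $\lesssim1$ simplices, and (3) follows.

If $M$ is closed, every component of the thin part is a tube. The same packing argument shows that $\PP_0\cup\PP_1$ has $\lesssim\vol M$ orbits. Since the tubes are disjoint and $\vol M\gtrsim1$, the number of simplices is
\begin{equation}\label{total}
\lesssim\vol M+\sum_{T\text{ short}}(\vol T)^\beta\lesssim(\vol M)^\beta .
\end{equation}

Finally, suppose that $M$ has finite volume and is not closed. We modify $\PP_1$ in each cusp before applying Lemma \ref{subdivide}. Place the cusp at infinity in the upper half-space $\{(z,y):z\in\R^{n-1},\ y>0\}$. Its stabilizer $G$ acts freely and cocompactly on $\R^{n-1}$, and by Bieberbach's theorems its translation subgroup has index $\lesssim1$. Scale so that the shortest translation has length $\epsilon$. Then every nontrivial element of $G$ moves every point of $\R^{n-1}$ by at least some $\epsilon'=\epsilon'(n,\mu)\in(0,\epsilon]$. On the horoball $\{y\ge1/2\}$ we have $D\le2\epsilon$. In the component of $\{D<\mu\}$ containing this horoball, $D\gtrsim1$ wherever $y\le2$.

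Take a maximal $G$-invariant $\epsilon'$-separated subset of $\R^{n-1}$, and consider the hemispheres of radius $1$ centered at its points. The set of points lying strictly outside all of them is $U=\{y>\varphi(z)\}$, where $\varphi$ is continuous and $G$-invariant with $0.9\le\varphi\le1$. So $G\backslash U$ is a product neighborhood of the cusp. A member of $\PP$ meeting $\partial U$ belongs to $\PP_1$ and meets $\lesssim1$ of the hemispheres. Replace it, equivariantly, by the polytopes into which these hyperplanes cut it.

The new family is tame, and the proofs of (1)--(3) are unaffected. Every member, and hence every simplex, now either lies in $\overline U$ or misses $U$. So the complement of the cusp neighborhoods is a subcomplex. Each original member of $\PP_1$ meeting the lift of this subcomplex has $D\gtrsim1$ at its center. The count \eqref{total} therefore applies to the subcomplex, and (4) is proved. \hfill$\Box$

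\end{document}
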